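\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{On universality and intermittency for correlated-in-time variants of the Kraichnan model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
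We show that the scaling exponents of the white-in-time Kraichnan model govern passive scalars advected by a class of H\"older continuous, non-Gaussian random flows in which each scale has its own positive correlation time. When small eddies are renewed much faster than they are deformed, every structure function of even order scales with exactly the Kraichnan exponent, throughout the inertial range and uniformly in the diffusivity. When the lifetime of an eddy is proportional to its turnover time, as in Kolmogorov's theory, the same holds up to an error in the exponent that vanishes with the constant of proportionality. As a consequence, these scalars are intermittent. In particular, the Obukhov--Corrsin prediction fails for high moments in a random flow with Kolmogorov scaling in both space and time.
\end{abstract}

\section{Introduction}

This paper concerns the small-scale statistics of a passive scalar $\theta$ solving
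\begin{equation}\label{eq.ad}
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta,
\end{equation}
where $u$ is a random, periodic, divergence-free field in dimension $d\ge2$. We compare two kinds of flow. The first is the Kraichnan flow, which is Gaussian and white in time, with roughness described by an exponent $\xi\in(0,2)$. The second, which we call a \emph{renewing cascade}, is a function bounded in $L^\infty_tC^\beta_x$. Its eddies of size $\ell$ have speed about $\epsilon^{-1}\ell^\beta$ and are replaced after a time about $\epsilon^2\ell^z$. Both are specified in Section~\ref{s.models}. In Section~\ref{s.comparison} we compare the two over a bounded range of scales, and in Section~\ref{s.exponents} we construct the scaling exponents of the Kraichnan model. In Section~\ref{s.universality} we prove Theorem~\ref{thm.main}, which says that a cascade has the exponents of the Kraichnan model with $\xi=2\beta+z$. In Section~\ref{s.anomalous} we deduce that the scalar it advects is intermittent.

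\subsection{Background and motivation}

The dimensional argument of Obukhov~\cite{Obu} and Corrsin~\cite{Cor} predicts that if velocity increments over a distance $r$ have size $r^{1/3}$, then so do the increments of an advected scalar. Measurements roughly agree at second order but not at higher orders: the $p$th moment of the increment scales like $r^{\zeta_p}$ with $\zeta_p$ far from linear in $p$~\cite{War,SS}. This is called \emph{intermittency}, or anomalous scaling.

Our theoretical understanding of it comes largely from Kraichnan's model~\cite{Kra68,Kra94}. Because that flow is white in time, the correlation functions of the scalar solve closed equations. The anomalous exponents were traced to zero modes of these equations and computed in formal perturbation theory in~\cite{GK,CFKL}, and were related to the motion of clusters of particles in~\cite{BGK}. See~\cite{FGV} for a review. At second order there is now a detailed rigorous theory, including anomalous diffusion and sharp anomalous regularization~\cite{LJR,Row,GGM,DGP,Row2}.

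No fluid is white in time, so one has to ask what these exponents say about any other flow. Rowan~\cite{Row} showed that the question is serious, by giving correlated-in-time flows that formally converge to a Kraichnan flow and yet have no anomalous diffusion. See~\cite{BBDM,CHR} for other random H\"older fields that do not behave turbulently. He singled out flows whose small scales decorrelate quickly as likely to behave differently. For such flows physicists have a precise prediction~\cite{Ant,CGHKV}, in terms of the \emph{Kubo number}, the ratio of the lifetime of an eddy to its turnover time. If the Kubo number vanishes at small scales, the exponents should be those of the Kraichnan model. If it is the same at all scales, as in Kolmogorov's theory, they should depend on it, and tend to the Kraichnan values as it tends to zero~\cite{CFL}.

The closest rigorous results are the following. Fannjiang~\cite{Fan} proved that scalars in rapidly decorrelating Ornstein--Uhlenbeck flows converge in law to the Kraichnan scalar. Such a limit theorem describes a fixed range of scales and does not determine the exponents of any one correlated flow. Armstrong and Vicol~\cite{AV} obtained anomalous diffusion for a deterministic flow whose small scales are transported by its large ones. Very recently, Fefferman and Mayboroda~\cite{FM} (see also~\cite{DL,JMDSE}) studied a random flow with scale-dependent renewal times and transported eddies, and proved Richardson dispersion, anomalous dissipation and an Obukhov--Corrsin--Yaglom law. Anomalous regularization for time-independent random fields of negative regularity is proved in~\cite{ABK}. To our knowledge, neither universality of the higher exponents nor intermittency has been proved for a homogeneous, rough random flow with positive correlation times.

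\subsection{Contributions of this paper}

In a renewing cascade the Kubo number at scale $\ell$ is about $\epsilon\ell^{\beta+z-1}$. A cascade has one further exponent $\sigma\in[0,\beta+z-1]$: seen from a particle carried by the larger eddies, an eddy of size $\ell$ changes by a relative amount $O(\epsilon\ell^\sigma)$ during its life. We give two examples in Subsection~\ref{ss.examples}. In the first the eddies stay where they are born, $z\ge1$ and $\sigma=z-1$. In the second they are swept by the larger eddies and $\sigma=\beta+z-1$. The second includes Kolmogorov scaling, $\beta=1/3$, $z=2/3$, $\sigma=0$.

Let $\T^d=(\R/2\pi\Z)^d$, and let $\|\cdot\|_p$ be the $L^p$ norm for the normalized measure on a period cell. To allow an imposed mean gradient, we take data in the space $\X_p$ of functions on $\R^d$ of the form $e\cdot x+\phi'(x)$ with $\phi'\in L^p(\T^d)$. Write $\delta_h\phi=\phi(\cdot+h)-\phi$ and
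\[
\omega_\phi(r):=\Big(\fint_{B_r}\|\delta_h\phi\|_p^p\,dh\Big)^{1/p},\qquad[\phi]_p:=\omega_\phi(1).
\]
For periodic $\phi$ of mean zero, $[\phi]_p$ is comparable to $\|\phi\|_p$. Given times $0<T_1<T_2$, the structure functions of the solution of~\eqref{eq.ad} are
\[
S_p(r):=\fint_{T_1}^{T_2}\fint_{B_r}\E\|\delta_h\theta_t\|_p^p\,dh\,dt.
\]

\begin{theorem}[Universality]\label{thm.main}
For every $d\ge2$, $\xi\in(0,2)$ and even integer $p\ge2$ there is a number $\zeta_p=\zeta_p(d,\xi)>0$ with the following property. Let $\gamma>0$, and let $u$ be one of
\begin{enumerate}
\item[(i)] the Kraichnan flow with exponent $\xi$ and cutoff scale $0<\eta\le\kappa^{1/\xi}$;
\item[(ii)] a renewing cascade with $2\beta+z=\xi$ and $\sigma>0$;
\item[(iii)] a renewing cascade with $2\beta+z=\xi$, $\sigma=0$ and $\epsilon\le\epsilon_0$, where $\epsilon_0>0$ depends only on $p$, $\gamma$ and the data of the cascade.
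\end{enumerate}
Then there is $C<\infty$, depending only on $p,\gamma,T_1,T_2$ and the data of the flow, such that for all $\kappa\in(0,1]$, all $\theta_0\in\X_p$ and all $r\in[\kappa^{1/\xi},1]$,
\begin{equation}\label{eq.main}
C^{-1}r^{\zeta_p+\gamma}\,\E[\theta_{T_2}]_p^p\le S_p(r)\le Cr^{\zeta_p-\gamma}\,[\theta_0]_p^p.
\end{equation}
\end{theorem}

The data of a flow are listed in Subsection~\ref{ss.drifts}, and do not include $\epsilon$ or $\eta$. Case (i) identifies $\zeta_p$ as the exponents of the Kraichnan model. Case (ii) involves no limit in the correlation time: one fixed flow has all the even-order exponents of the white-in-time model, whatever the shape and law of its eddies.

The factor on the left of~\eqref{eq.main} only asks that some scalar remain at time $T_2$. With a mean gradient $e\neq0$ it is at least $c|e|^p$ for all $T_2$ and $\kappa$, since $\delta_h\theta_t$ has mean $e\cdot h$. For a cascade and nonconstant periodic data it is bounded below uniformly in $\kappa$ at least when $T_2$ is small, because each Fourier coefficient of $\theta$ is Lipschitz in time uniformly in $\kappa$.

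To deduce intermittency we need two facts about the Kraichnan exponents. The first is classical. The second is expected on physical grounds, and we include a short proof because we know of no published one.

\begin{theorem}\label{thm.exponents}
We have $\zeta_2=2-\xi$ and $\zeta_p/p\to0$ as $p\to\infty$.
\end{theorem}

\begin{corollary}[Intermittency in correlated-in-time flows]\label{cor.main}
Let $\gamma>0$ and $\theta_0=x_1$. Let $u$ be a renewing cascade, with $\epsilon$ sufficiently small if $\sigma=0$. There are $p_0,C<\infty$ such that for all $p\ge p_0$, $\kappa\in(0,1]$ and $r\in[\kappa^{1/\xi},1]$,
\[
C^{-1}r^{2-\xi+\gamma}\le S_2(r)\le Cr^{2-\xi-\gamma}\qquad\text{and}\qquad S_p(r)^{1/p}\ge C^{-1}r^\gamma.
\]
\end{corollary}

For Kolmogorov scaling $\xi=4/3$. Thus $S_2$ has nearly the Obukhov--Corrsin exponent $2/3$, while the prediction $S_p\approx r^{p/3}$ fails by a power of $r$ for large $p$. The velocity is bounded in $C^{1/3}$ by a deterministic constant, so the intermittency is not inherited from large fluctuations of the flow.

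Let us note what is not proved. For Kolmogorov scaling the Kubo number must be small, and we do not show that the exponents vary with it. We do not identify the first anomalous order. Our eddies are bounded and have finite lifetimes, so Gaussian Ornstein--Uhlenbeck flows and the time-mollified Kraichnan flow are not covered.

We now outline the proof. At scale $R$, and over times $R^{2-\xi}$, a cluster of particles in a cascade moves almost as in the self-similar Kraichnan model, whatever has happened in the past. So the two models transfer oscillation of the scalar from scale $R$ to scale $R/M$ in almost the same way, for any fixed $M$. Iterating this gives the upper bound, in the manner of the compactness method of Avellaneda and Lin~\cite{AL}. The lower bound is harder, since the scalar might avoid the profiles for which the transfer is largest. The key point, Lemma~\ref{lem.linear}, is that \emph{linear} profiles are essentially extremal. Every scalar is locally linear after mollification, so every scalar transfers oscillation at the extremal rate.

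\section{The models}\label{s.models}

\subsection{Specification of the random drifts}\label{ss.drifts}

Throughout, $\mu:=2-\xi$, $\jp h:=1+|h|$, and a dyadic number is an element of $2^\Z$. We set
\[
A(x):=|x|^\xi\Big(\Big(1+\frac{\xi}{d-1}\Big)I-\frac{\xi}{d-1}\frac{x\otimes x}{|x|^2}\Big).
\]
Up to a factor, $A$ is the only matrix field that is $O(d)$-equivariant, divergence-free and homogeneous of degree $\xi$.

The \emph{Kraichnan flow} is the centered Gaussian field on $\T^d$ with covariance $\delta(t-t')D(x-x')$, where
\[
D(x)=\sum_{k\ne0}\hat D(k)e^{ik\cdot x},\qquad\hat D(k)=c_0|k|^{-d-\xi}\rho(\eta|k|)\Big(I-\frac{k\otimes k}{|k|^2}\Big).
\]
Here $\eta>0$, and $\rho$ is smooth, decreasing and rapidly decaying with $\rho(0)=1$. Equation~\eqref{eq.ad} is read in the Stratonovich sense. This is the model of~\cite{Row} with $\xi=2\alpha$. The constant $c_0$ only sets the unit of time. By convergence of Riemann sums we can choose it so that
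\begin{equation}\label{eq.D}
|D(0)-D(x)|\le C|x|^\xi,\qquad R^{-\xi}\big(D(0)-D(Rx)\big)\to A(x)\quad\text{as }R\to0,\ \eta/R\to0,
\end{equation}
locally uniformly in $x$. The data of this flow are $d,\xi,\rho$.

For the correlated-in-time flows, fix $\beta\in(0,1)$ and $z\ge1-\beta$ with $\xi:=2\beta+z<2$. Note that then $\xi>1$. Fix also $\sigma\in[0,\beta+z-1]$, $\epsilon\in(0,1]$ and a bounded function $\chi$ on $[0,1]$ with integral $1$. Let $\ell_j:=2^{-j}$, let $\tau_j$ be the largest dyadic number not exceeding $\epsilon^2\ell_j^z$, and put
\[
U_j:=(\ell_j^\xi/\tau_j)^{1/2}\approx\epsilon^{-1}\ell_j^\beta,\qquad I_{j,n}:=[n\tau_j,(n+1)\tau_j).
\]
The intervals $I_{j,n}$ are nested as $j$ increases.

\begin{definition}\label{def.cascade}
A \emph{renewing cascade} is a random field $u=\sum_{j\ge0}u_j$ on $[0,\infty)\times\T^d$ whose layers are
\[
u_j(t,x)=U_j\,\chi(t/\tau_j-n)\,w_{j,n}(t,x),\qquad t\in I_{j,n},
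\]
and which has the following properties. We write $\bar w_{j,n}:=w_{j,n}(n\tau_j,\cdot)$ and $u_{<j}:=\sum_{i<j}u_i$.
\begin{enumerate}
\item[(A1)] There are independent random variables $\varsigma_{j,n}$ such that $w_{j,n}$ is a function of $\varsigma_{j,n}$ and of those $\varsigma_{i,m}$ with $i<j$ and $I_{i,m}\supset I_{j,n}$. Its average over $\varsigma_{j,n}$ vanishes, and $\bar w_{j,n}$ is a function of $\varsig ma_{j,n}$ alone.
\item[(A2)] $\nabla\cdot w_{j,n}=0$ and $|\nabla^mw_{j,n}|\le\Lambda\ell_j^{-m}$ for $m=0,1,2$.
\item[(A3)] For $|x-x'|\le1$ we have $\E\,\bar w_{j,n}(x)\otimes\bar w_{j,n}(x')=\Gamma((x-x')/\ell_j)$, where $\Gamma$ is bounded, even and $C^2$, and $\sum_{j\in\Z}\ell_j^\xi(\Gamma(0)-\Gamma(x/\ell_j))=A(x)$.
\item[(A4)] For every trajectory $y$ of $u_{<j}$, every $t\in I_{j,n}$ and $m=0,1$,
\[
|\nabla^mw_{j,n}(t,y_t)-\nabla^m\bar w_{j,n}(y_{n\tau_j})|\le\Lambda\epsilon\ell_j^{\sigma-m}.
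\]
\end{enumerate}
The data of the cascade are $d,\beta,z,\sigma,\chi,\Lambda,\Gamma$.
\end{definition}

The Kubo number of layer $j$ is $k_j:=U_j\tau_j/\ell_j$. Directly from the definitions,
\begin{equation}\label{eq.sizes}
k_j\le\epsilon\ell_j^\sigma,\quad\tau_j=k_j^2\ell_j^\mu,\quad U_jk_j=\ell_j^{\xi-1},\quad|u_{\ge j}|\le CU_j,\quad|\nabla u_{\le j}|\le CU_j/\ell_j.
\end{equation}
In particular $\|u\|_{L^\infty_tC^\beta_x}\le C/\epsilon$. Constants $C,c$ may depend on the data and on $p$, but never on $\epsilon,\eta,\kappa$.

\subsection{Two examples: fixed and swept eddies}\label{ss.examples}

Let $V_0\ne0$ be any smooth divergence-free field supported in $B_1$, and let
\[
V(x):=\pm\varrho^{(\xi-d)/2}\,O\,V_0(O^Tx/\varrho),
\]
where the sign, $O\in O(d)$ and $\log_2\varrho\in[-1,0]$ are independent and uniform. Let $\varsigma_{j,n}$ consist of a uniform random translate of the lattice $2\pi\ell_j\Z^d$ in $\T^d$, together with an independent copy $V_c$ of $V$ for each of its points $c$. We set
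\[
w_{j,n}(t,x):=\sum_cV_c\big((x-c_t)/\ell_j\big),\qquad c_{n\tau_j}=c.
\]
The covariance at birth is $\Gamma(x)=(2\pi)^{-d}\E\int V(y+x)\otimes V(y)\,dy=\E\varrho^\xi\Gamma_0(x/\varrho)$, with $\Gamma_0$ equivariant and divergence-free. The sum in (A3) is therefore
\[
\frac1{\log2}\int_0^\infty\varrho^\xi\big(\Gamma_0(0)-\Gamma_0(x/\varrho)\big)\frac{d\varrho}\varrho.
\]
This is homogeneous of degree $\xi$, so it equals $A$ once $V_0$ is multiplied by a suitable constant.

\emph{First example: fixed eddies.} Let $z\ge1$ and $c_t\equiv c$. Then (A1)--(A3) are clear. A trajectory moves at most $\tau_j\|u_{<j}\|_\infty\le C\epsilon\ell_j^z$ during $I_{j,n}$, which gives (A4) with $\sigma=z-1$. For $\chi\equiv1$ each layer is piecewise constant and i.i.d.\ in time, like the flows of~\cite[Section~5]{Row}.

\emph{Second example: swept eddies.} Following the idea of~\cite{AV,FM}, let $\dot c_t=u_{<j}(t,c_t)$. The random signs give (A1). If (A2) holds for the layers $i<j$, then during $I_{j,n}$ the flow of $u_{<j}$ changes distances by a factor of at most $e^{Ck_j}$. For $\epsilon$ small this factor is less than $2$, so the eddies of layer $j$ remain disjoint and (A2) follows by induction. The same bound shows that a trajectory moves by at most $Ck_j\ell_j$ relative to any eddy that it meets. Thus (A4) holds with $\sigma=\beta+z-1$.

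Both examples are homogeneous in law. Both are continuous in time if $\chi$ is continuous and vanishes at $0$ and $1$.

\subsection{Specification of the particle motion}

Let $P_{t_0,t}$ be the solution operator of~\eqref{eq.ad}. A \emph{particle} is a solution in $\R^d$ of $dX=u(t,X)\,dt+\sqrt{2\kappa}\,dB$. Different particles share $u$ and have independent Brownian motions. For a cascade we always take $\kappa>0$, so there is a unique strong solution. For the Kraichnan flow we also allow $\kappa=0$; the equation generates a smooth volume-preserving stochastic flow~\cite{Kun}, and its It\^o and Stratonovich forms agree. In all cases $P_{t_0,t}$ is positive, fixes constants and preserves $\X_p$. If $X^x$ starts from $x$ at time $t_0$, then
\begin{equation}\label{eq.duality}
\int_{\R^d}f\,P_{t_0,t}\phi=\int_{\R^d}\phi(x)\,\E_Bf(X^x_t)\,dx,
\end{equation}
where $\E_B$ averages over the Brownian motion only.

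Let $\F_t$ be generated by the Kraichnan flow before time $t$, or by the $\varsigma_{j,n}$ with $n\tau_j<t$. We write $\P_t$ and $\E_t$ for conditioning on $\F_t$, that is, for freezing these variables and integrating out the rest. The flow enters our argument through two facts about particles, whose proofs we defer to Appendix~\ref{a.particles}.

\begin{proposition}\label{prop.increments}
Let $R>0$ and $\kappa\le R^\xi$. Let $Z$ be the difference of two particles started at time $t_0$ with $|Z_{t_0}|\le R$, and let $T$ be the first time that $|Z|=2R$. For $q\ge2$ and $t_0\le t\le t'\le t+R^\mu$,
\begin{equation}\label{eq.increments}
\|Z_{t'\wedge T}-Z_{t\wedge T}\|_{L^q(\P_{t_0})}\le C_qR^{\xi/2}(t'-t)^{1/2}.
\end{equation}
Consequently, if $|Z_{t_0}|=R$, then for all $t>0$ and $m\ge1$,
\begin{equation}\label{eq.tail}
\P_{t_0}\big(|Z_{t_0+t}|\le R/2\big)\le C_m(t/R^\mu)^m.
\end{equation}
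\end{proposition}

The second fact involves the relative motion of particles in the self-similar Kraichnan model. Given $h=(h_1,\dots,h_m)\in(\R^d)^m$ with $0,h_1,\dots,h_m$ distinct, let $H$ be the continuous local martingale with $H_0=h$ and
\begin{equation}\label{eq.H}
d\langle H^a,H^b\rangle=\big(A(H^a)+A(H^b)-A(H^a-H^b)\big)\,dt.
\end{equation}
While the points $0,H^1,\dots,H^m$ are distinct, the diffusion matrix is smooth and nonnegative. It therefore has a locally Lipschitz square root~\cite[Section~5.2]{SV}. If $Z$ is the difference of two of these points, then $|Z|$ has generator $r^{1-d}\partial_rr^{d-1+\xi}\partial_r$. Hence, as is well known~\cite{BGK,LJR},
\begin{equation}\label{eq.bessel}
2\mu^{-2}|Z|^\mu\ \text{ is a squared Bessel process of dimension }2d/\mu>2.
\end{equation}
So there is neither collision nor explosion, and the law of $H$ is unique. We denote its expectation by $\E^h$. The family of laws is invariant under $O(d)$ and under the scaling $(t,h)\mapsto(L^\mu t,Lh)$.

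We call a scale $R$ \emph{$\nu$-inertial} if $R\le\nu$, $\kappa\le\nu R^\xi$, and in addition $\eta\le\nu R$ for the Kraichnan flow, or $\epsilon R^\sigma\le\nu$ for a cascade.

\begin{proposition}\label{prop.limit}
Fix $h$ as above. Consider any sequence of flows with the same data, of diffusivities, of times $t_0$, of realizations of the past $\F_{t_0}$, of points $x$, and of $\nu$-inertial scales $R$ with $\nu\to0$. Start particles $X^0,X^1,\dots,X^m$ at time $t_0$ from $x,x+Rh_1,\dots,x+Rh_m$. Then under $\P_{t_0}$ the process $t\mapsto R^{-1}(X^a-X^0)_{t_0+R^\mu t}$, $1\le a\le m$, converges in law to $H$.
\end{proposition}

\section{Comparison with the self-similar Kraichnan model}\label{s.comparison}

From now on $p$ is an even integer. Since we often rescale, we allow the functions in $\X_p$ to have any period $2\pi L$. Let $G_r$ be the centered Gaussian density with covariance $r^2I$. Besides $\omega_\phi$ we use a smooth measure of oscillation,
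\[
g_\phi(r):=r\|\nabla G_r*\phi\|_p.
\]
The following hold with constants depending only on $d$ and $m\geq 1$, and in particular not on $p$:
\begin{gather}
\|\delta_h\phi\|_p\le C_0\jp{h/r}\,\omega_\phi(r),\qquad\omega_\phi(R)\le C_0\jp{R/r}\,\omega_\phi(r),\label{eq.E1}\\
\|\phi-G_r*\phi\|_p+r^m\|\nabla^mG_r*\phi\|_p\le C_m\,\omega_\phi(r),\label{eq.E2}\\
\|G_{2r}*\phi-G_r*\phi\|_p\le C_0\,g_\phi(r),\qquad g_\phi(R)\le(R/r)\,g_\phi(r)\quad(r\le R),\label{eq.E3}\\
\omega_\phi(R)\le C_0\,\omega_\phi(r)+C_0\sum_{r\le\ell\le R}g_\phi(\ell)\qquad(r\le R;\ r,\ell,R\text{ dyadic}).\label{eq.E4}
\end{gather}
Indeed, \eqref{eq.E1} follows from the subadditivity of $h\mapsto\|\delta_h\phi\|_p$, and \eqref{eq.E2} follows by integrating it against $G_r$ and $|\nabla^mG_r|$. The semigroup property of Gaussians gives~\eqref{eq.E3}, and telescoping gives~\eqref{eq.E4}. When a second exponent $q$ is in play we write $\omega^{(q)}_\phi$.

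\begin{lemma}[Interpolation]\label{lem.interp}
Let $\mathcal T$ be a linear map from the functions in $\X_2$ of a given period to functions on a probability space. Suppose that $\|\mathcal T\phi\|_{L^q}\le A_q\,\omega^{(q)}_\phi(R)$ for $q=2$ and $q=2p$. Then
\[
\|\mathcal T\phi\|_{L^p}\le C(d,p)\,A_2^{1/(p-1)}A_{2p}^{1-1/(p-1)}\,\omega_\phi(R).
\]
\end{lemma}

\begin{proof}
For a periodic vector field $F$, let $\nabla\psi_F$ be its gradient part, including its mean. For periodic $f$, the Calder\'on--Zygmund inequality shows that $\phi=f+R^{-1}\psi_F$ satisfies $\omega^{(q)}_\phi(R)\le C_q(\|f\|_q+\|F\|_q)$. By scaling, $C_q$ is independent of the period. Apply the Riesz--Thorin theorem to $(f,F)\mapsto\mathcal T(f+R^{-1}\psi_F)$. Then take $f=\phi-G_R*\phi$ and $F=R\nabla G_R*\phi$, and use~\eqref{eq.E2}.
\end{proof}

Our first estimate says that oscillation at scale $R$ grows at most by a constant in time $R^\mu$. It also controls the scales at which molecular diffusion matters.

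\begin{lemma}\label{lem.prop}
Let $\kappa\le R^\xi$ and $\phi_t:=P_{t_0,t_0+t}\phi$. For $t\le R^\mu$,
\begin{equation}\label{eq.prop}
\E_{t_0}\omega_{\phi_t}(R)^p\le C\omega_\phi(R)^p.
\end{equation}
If $\kappa>0$ and $\ell\le R$, then also
\begin{equation}\label{eq.diss}
\Big(\fint_0^{R^\mu}\E_{t_0}\omega_{\phi_t}(\ell)^p\,dt\Big)^{1/p}\le C\Big(\frac{\ell^2}{\kappa R^\mu}\Big)^{\frac1{2(p-1)}}\omega_\phi(R).
\end{equation}
\end{lemma}

\begin{proof}
Write $P=P_{t_0,t_0+t}$. Apply $P\otimes P$ to $|\phi(x)-\phi(x')|^p$, evaluate at $(y,y+h)$, and average over $y\in\T^d$ and $h\in B_R$. Call the result $J_p$. By~\eqref{eq.duality}, \eqref{eq.tail} and~\eqref{eq.E1},
\[
\E_{t_0}J_p=\frac1{|B_R|}\int_{\R^d}\fint_{\T^d}|\delta_h\phi(x)|^p\,\P_{t_0}\big(|X^{x+h}_{t_0+t}-X^x_{t_0+t}|\le R\big)\,dx\,dh\le C\omega_\phi(R)^p.
\]
Jensen's inequality gives $\omega_{\phi_t}(R)^p\le J_p$, and so~\eqref{eq.prop}.

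For $p=2$ we have $J_2\ge2\fint(P(\phi^2)-(P\phi)^2)$. The variance $P(\phi^2)-(P\phi)^2$ is periodic and solves~\eqref{eq.ad} with source $2\kappa|\nabla\phi_t|^2$. Its mean is therefore $2\kappa\int_0^t\|\nabla\phi_{t'}\|_2^2\,dt'$, which is the fluctuation--dissipation relation of~\cite{DE}. Since $\omega^{(2)}_{\phi_t}(\ell)\le\ell\|\nabla\phi_t\|_2$, this proves~\eqref{eq.diss} for $p=2$. For general $p$, apply Lemma~\ref{lem.interp} to $\phi\mapsto\delta_h\phi_t(x)$, viewed as a function of $t\in[0,R^\mu]$, $h\in B_\ell$, $x$ and the flow. Here $A_{2p}\le C$ by~\eqref{eq.E1} and~\eqref{eq.prop}.
\end{proof}

We now describe the transfer of oscillation in the limit model. For $h\in(\R^d)^p$ put
\[
\Psi_r(h):=\prod_{i=1}^{p/2}r^2\,\nabla G_r(h_{2i-1})\cdot\nabla G_r(h_{2i}),\qquad K_{t,r}(h):=\E^h\Psi_r(H_t).
\]
For $f$ integrable on $\R^d$ against some power of $\jp h$, and for $\phi\in\X_p$, define
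\[
n_{t,r}(f)^p:=\int K_{t,r}(h)\prod_{a=1}^pf(h_a)\,dh,\qquad N_{t,r}(\phi)^p:=\fint n_{t,r}\big(\phi(x+\cdot)\big)^p\,dx.
\]

\begin{proposition}[Comparison]\label{prop.comparison}
The map $n_{t,r}$ is a seminorm that vanishes on constants. For every $t,r,\gamma>0$ there is $\nu>0$ such that, if $R$ is $\nu$-inertial and $t_0\ge0$, then almost surely, for all $\phi\in\X_p$ of period $2\pi$,
\begin{equation}\label{eq.comparison}
\Big|\,\big\|g_{P_{t_0,t_0+tR^\mu}\phi}(rR)\big\|_{L^p(\P_{t_0})}-N_{t,r}\big(\phi(R\,\cdot)\big)\Big|\le\gamma\,\omega_\phi(R).
\end{equation}
\end{proposition}

\begin{proof}
Measure lengths in units of $R$, and times from $t_0$ in units of $R^\mu$. Let $P$ be the solution operator at time $t$ and let $X^0$ start from $x$. Since $P$ fixes constants, we may replace $\phi$ by $\phi-\phi(x)$ in $\nabla G_r*P\phi$. Expanding the $p$th power and using~\eqref{eq.duality} in each factor gives
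\begin{equation}\label{eq.kernel}
\E_{t_0}\big|r\nabla G_r*P\phi(X^0_t)\big|^p=\int K^x(h)\prod_{a=1}^p\delta_{h_a}\phi(x)\,dh,\qquad K^x(h):=\E_{t_0}\Psi_r\big((X^a_t-X^0_t)_{a=1}^p\big),
\end{equation}
where $X^a$ starts from $x+h_a$. Applying~\eqref{eq.tail} to the largest $h_a$ shows that $|K^x(h)|\le C_{m,t,r}\jp h^{-m}$ for every $m$. The same bound holds with absolute values on each factor of $\Psi_r$, which justifies the expansion.

Take any sequence of flows, diffusivities, times and scales with $\nu\to0$. By Proposition~\ref{prop.limit}, for almost every $h$ the essential supremum of $|K^x(h)-K_{t,r}(h)|$ over $x$ and the past tends to zero. By dominated convergence, it tends to zero in $L^1(\jp h^mdh)$ for every $m$. Hence $n_{t,r}(f)$ is the limit of $\|r\nabla G_r*Pf(X^0_t)\|_{L^p(\P_{t_0})}$ with $x=0$, and this is a seminorm vanishing on constants.

Particles preserve Lebesgue measure on the torus, so the average over $x$ of~\eqref{eq.kernel} is $\E_{t_0}g_{P\phi}(r)^p$. By H\"older's inequality and~\eqref{eq.E1}, $\fint\prod_a|\delta_{h_a}\phi(x)|\,dx\le C\jp h^p\omega_\phi(1)^p$. Thus $|\E_{t_0}g_{P\phi}(r)^p-N_{t,r}(\phi)^p|\le o(1)\,\omega_\phi(1)^p$ uniformly in $\phi$. Since the sequence was arbitrary, \eqref{eq.comparison} follows.
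\end{proof}

Note that the error in~\eqref{eq.comparison} is relative to the oscillation at scale $R$, and that $\phi$ may depend on the past. This is what allows us to iterate it, even though high moments are carried by very rare events.

The proof also gives, for $r\le1$ and every $m$,
\begin{equation}\label{eq.crude}
n_{1,r}(f)\le C_mr^{-d}\int|f(y)|\jp y^{-m}dy.
\end{equation}
The seminorm $n_{t,r}$ is $O(d)$-invariant, and $N_{t,r}$ is a continuous, translation-invariant seminorm. By scaling, convexity and~\eqref{eq.E3} respectively,
\begin{equation}\label{eq.Nprops}
N_{L^\mu t,Lr}(\phi)=N_{t,r}(\phi(L\,\cdot)),\qquad N_{t,r}(G*\phi)\le N_{t,r}(\phi),\qquad N_{t,R}\le(R/r)N_{t,r}\quad(r\le R),
\end{equation}
where $G$ is any centered, possibly degenerate, Gaussian measure.

To study $N$ we use one particular approximating sequence. Let $P^L_t$ be the solution operator of the Kraichnan flow with $\kappa=0$ and $\eta=L^{-2}$, in the units of $R=1/L$. This flow has period $2\pi L$ and Fourier coefficients
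\[
\hat D^L(k)=c_0L^{-d}|k|^{-d-\xi}\rho(|k|/L)\Big(I-\frac{k\otimes k}{|k|^2}\Big),\qquad0\ne k\in L^{-1}\Z^d.
\]
Let $L\to\infty$ so that $2\pi L$ is a multiple of the period of $\phi$. Then
\begin{equation}\label{eq.reference}
N_{t,r}(\phi)=\lim_{L\to\infty}\big\|g_{P^L_t\phi}(r)\big\|_{L^p(\P)},\qquad N_{2,r}(\phi)=\lim_{L\to\infty}\big\|N_{1,r}(P^L_1\phi)\big\|_{L^p(\P)}.
\end{equation}
The first identity is~\eqref{eq.comparison}. For the second, apply~\eqref{eq.comparison} from time $1$ to $P_1^L\phi$, and bound the error with~\eqref{eq.prop}.

\section{The Kraichnan exponents}\label{s.exponents}

For $r\le1$ we define the largest transfer from scale $1$ to scale $r$, and the corresponding exponents, by
\[
a_p(r):=\sup_\phi\frac{N_{1,r}(\phi)}{\omega_\phi(1)},\qquad s_p:=\limsup_{r\to0}\frac{\log a_p(r)}{\log r},\qquad\zeta_p:=p\,s_p.
\]
The supremum is over nonconstant $\phi\in\X_p$ of all periods. These numbers depend only on $d,\xi,p$. The transfer from a linear function is
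\[
b_t(r):=n_{t,r}(x_1)=N_{t,r}(x_1).
\]
Since $\nabla G_r*P^L_tx_1$ has mean $e_1$, we have $r\le b_1(r)\le a_p(r)$, and so $s_p\le1$. With $L_2:=2^{1/\mu}$, \eqref{eq.Nprops} gives
\begin{equation}\label{eq.b2}
b_1(r)\le L_2\,b_1(r/L_2)=b_2(r).
\end{equation}

\begin{proposition}\label{prop.two}
We have $\zeta_2=\mu$. For every $p$ we have $a_p(r)\le Cr^{s_*}$ with $s_*:=\mu/(2p-2)$, and in particular $s_p\ge s_*>0$.
\end{proposition}

\begin{proof}
Let $p=2$. By Parseval's identity, $g_\psi(r)^2=\int\Upsilon_r(h)\|\delta_h\psi\|_2^2\,dh$ with $\Upsilon_r:=\frac12r^2\Delta G_{\sqrt2r}$. Take $\psi=P^L_1\phi$, change variables along the flow, and let $L\to\infty$ using~\eqref{eq.tail} and Proposition~\ref{prop.limit} with $m=1$. We obtain
\[
N_{1,r}(\phi)^2=\int\|\delta_h\phi\|_2^2\,\E^h\Upsilon_r(H_1)\,dh=\int\Upsilon_r(h)\,\E^hF(|H_1|)\,dh,
\]
where $F(|h|)\le C\jp h^2\omega_\phi(1)^2$ is the spherical mean of $\|\delta_h\phi\|_2^2$. The second equality holds because $\Upsilon_r$ is radial and $|H|$ is reversible for the radial part of Lebesgue measure.

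By~\eqref{eq.bessel}, $2\mu^{-2}|H_1|^\mu$ is a noncentral $\chi^2$ variable. That is, it is $\chi^2$ with $2d/\mu+2i$ degrees of freedom, where $i$ is Poisson with mean $\mu^{-2}|h|^\mu$. Normalize $\omega_\phi(1)=1$, and let $F_i$ be the mean of $F(|H_1|)$ given $i$. It grows at most polynomially in $i$, so
\[
\E^hF(|H_1|)=F_0+(F_1-F_0)\mu^{-2}|h|^\mu+O\big(|h|^{2\mu}\jp h^C\big).
\]
Now $\int\Upsilon_r=0$, and $\int\Upsilon_r|h|^\mu\,dh$ is a positive multiple of $r^\mu$ because $\Delta|h|^\mu>0$. Hence $N_{1,r}(\phi)^2=c(F_1-F_0)r^\mu+O(r^{2\mu})$. This is at most $Cr^\mu$. For linear $\phi$ the function $F$ is strictly increasing, so $F_1>F_0$. Thus $a_2(r)^2$ is comparable to $r^\mu$ for small $r$.

For general $p$, apply Lemma~\ref{lem.interp} to $\phi\mapsto r\nabla G_r*P^L_1\phi$. We have $A_2\le a_2(r)+o(1)$ by~\eqref{eq.comparison}, and $A_{2p}\le C$ by \eqref{eq.E1}, \eqref{eq.E2} and~\eqref{eq.prop}. Then let $L\to\infty$.
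\end{proof}

We come to the main step. The flow turns a linear function into a random field containing all frequencies, and any smooth profile can be written as a weighted average of the realizations of that field. So no profile transfers much more than a linear one.

\begin{lemma}[Linear data are extremal]\label{lem.linear}
For every $\gamma>0$ there is $C_\gamma$ such that for all $r\le1$ and all smooth $f$,
\begin{align}
n_{1,r}(f)&\le C_\gamma r^{-\gamma}b_2(r)\sum_{m=0}^{2d+2}\int|\nabla^mf(y)|\jp y^{-d-3}\,dy,\label{eq.local}\\
a_p(r)&\le C_\gamma r^{-\gamma}b_2(r).\label{eq.ab}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: the spectrum generated by linear data.} Let $\vartheta_t:=P^L_tx-x$. This is a periodic, $\R^d$-valued random field, homogeneous in law. Write $E_k(t):=\E|\hat\vartheta_t(k)|^2$. We claim that
\begin{equation}\label{eq.spectrum}
E_k(1)\ge cL^{-d}\jp k^{-d-2}\qquad\text{for }0<|k|\le cL.
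\end{equation}
If $W$ is the time integral of the flow, then $d\vartheta=\frac12D^L(0):\nabla^2\vartheta\,dt-dW\cdot\nabla\vartheta-dW$. By It\^o's formula and $\hat D^L(k)k=0$, we get the usual equation for the spectrum,
\[
\dot E_k=\sum_q\big(k\cdot\hat D^L(q)k\big)(E_{k-q}-E_k)+\operatorname{tr}\hat D^L(k).
\]
Let $\mathsf k_t$ be the Markov chain started at $k$ that jumps from $k'$ to $k'-q$ at rate $k'\cdot\hat D^L(q)k'$. Let $T$ be its exit time from the ball $B(k,|k|/2)$. Since $E\ge0$, the comparison principle on this finite set gives
\[
E_k(1)\ge\E\int_0^{1\wedge T}\operatorname{tr}\hat D^L(\mathsf k_t)\,dt\ge cL^{-d}|k|^{-d-\xi}\,\E(1\wedge T).
\]
Take a smooth cutoff at scale $|k|$ that is $0$ at $k$ and $1$ outside the ball. The rates are even in $q$, so inside the ball the generator applied to this cutoff is at most
\[
C|k|^2L^{-d}\sum_{q\ne0}|q|^{-d-\xi}\min(1,|q|^2/|k|^2)\le C|k|^\mu.
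\]
Hence $\P(T\le t)\le C|k|^\mu t$ and $\E(1\wedge T)\ge c\jp k^{-\mu}$. This proves~\eqref{eq.spectrum}.

\emph{Step 2: smooth data.} Let $f$ be real with $\hat f\in C_c^\infty$, and let $f^L$ be its $2\pi L$-periodization, with Fourier coefficients $f_k=(2\pi L)^{-d}\hat f(k)$. For large $L$ define the random vector
\[
\Theta:=\sum_{k\ne0}f_k\,\overline{\hat\vartheta_1(k)}\big/E_k(1)\in\R^d.
\]
By homogeneity, distinct Fourier coefficients of $\vartheta_1$ are orthogonal. Therefore $\E\,\Theta\cdot\vartheta_1(x)=f^L(x)-f_0$, and by~\eqref{eq.spectrum},
\[
\E|\Theta|^2=\sum_{k\ne0}\frac{|f_k|^2}{E_k(1)}\le CL^{-d}\sum_k|\hat f(k)|^2\jp k^{d+2}.
\]
Since $n_{1,r}$ is a continuous seminorm and $\vartheta_1$ is homogeneous,
\[
n_{1,r}(f^L)\le\sum_{i=1}^d\E\,|\Theta_i|\,n_{1,r}(\vartheta^i_1)\le\|\Theta\|_{L^2(\P)}\sum_{i=1}^d\big\|N_{1,r}(P^L_1x_i-x_i)\big\|_{L^p(\P)}.
\]
Let $L\to\infty$. By~\eqref{eq.reference} and~\eqref{eq.b2}, each term of the last sum has limit superior at most $b_2(r)+b_1(r)\le2b_2(r)$. Using~\eqref{eq.crude} on the left, we obtain
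\begin{equation}\label{eq.sobolev}
n_{1,r}(f)\le C\,b_2(r)\,\|f\|_{H^{d/2+1}(\R^d)}.
\end{equation}
By density and~\eqref{eq.crude}, this holds for all $f\in H^{d/2+1}(\R^d)$.

Now split a general smooth $f$ as $\sum_{y\in\Z^d}f^{(y)}$ by a smooth partition of unity at scale $1$. By~\eqref{eq.sobolev} and Sobolev embedding, and then by~\eqref{eq.crude} and $b_2(r)\ge r$,
\[
n_{1,r}(f^{(y)})\le C_m\,b_2(r)\min\big(1,r^{-d-1}\jp y^{-m}\big)\|f^{(y)}\|_{W^{2d+2,1}}.
\]
We may assume $\gamma<1$. Bound the minimum by the $\gamma/(d+1)$ power of its second entry, take $m$ large, and sum over $y$. This gives~\eqref{eq.local}.

\emph{Step 3: rough data.} Let $\omega_\phi(1)=1$ and $\psi:=P^L_1\phi$. By~\eqref{eq.prop}, $\|\omega_\psi(1)\|_{L^p(\P)}\le C$. For dyadic $\ell<\ell'\le1$ write
\[
\psi=G_{\ell'}*\psi+(G_\ell*\psi-G_{\ell'}*\psi)+(\psi-G_\ell*\psi).
\]
For the first term, apply~\eqref{eq.local} to $y\mapsto\delta_y(G_{\ell'}*\psi)(x)$ and take the $L^p$ norm in $x$. By~\eqref{eq.E1} and~\eqref{eq.E2},
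\[
N_{1,r}(G_{\ell'}*\psi)\le C_{\gamma,\ell'}\,r^{-\gamma}b_2(r)\,\omega_\psi(1).
\]
For the second term, the definition of $a_p$ and~\eqref{eq.E3} give the bound $Ca_p(r)\sum g_\psi(\ell'')$, summed over dyadic $\ell''\in[\ell,\ell']$. By~\eqref{eq.reference} and Proposition~\ref{prop.two}, its $L^p(\P)$ norm has limit superior at most $C(\ell')^{s_*}a_p(r)$ as $L\to\infty$. For the third term, move the convolutions onto the kernel:
\[
N_{1,r}(\psi-G_\ell*\psi)^p\le C\omega_\psi(1)^p\int\big|(I-G_\ell*)^{\otimes p}K_{1,r}\big|(h)\,\jp h^p\,dh.
\]
The integral does not depend on $L$ and tends to zero with $\ell$.

Letting $L\to\infty$ in~\eqref{eq.reference} and then $\ell\to0$, we get
\[
N_{2,r}(\phi)\le\big(C_{\gamma,\ell'}\,r^{-\gamma}b_2(r)+C(\ell')^{s_*}a_p(r)\big)\,\omega_\phi(1)
\]
for every $\phi$. By~\eqref{eq.Nprops}, $N_{1,r}(\phi)\le L_2N_{1,r/L_2}(\phi)=L_2N_{2,r}(\phi(\cdot/L_2))$. So $a_p(r)$ is at most a constant times the bracket above. Fix $\ell'$ small enough to absorb the second term. This gives~\eqref{eq.ab}.
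\end{proof}

We now turn this into a lower bound valid for all data. For $s>0$ let $c_s:=(1-2^{-s})/(8C_0)$, with $C_0$ from~\eqref{eq.E4}. We say that \emph{$s$ is attained} if there are $t>0$ and a dyadic $M\ge2$ such that
\begin{equation}\label{eq.attained}
N_{t,1/M}(\phi)\ge4M^{-s}\big(g_\phi(1)-c_s\,\omega_\phi(1)\big)\qquad\text{for all }\phi\in\X_p.
\end{equation}

\begin{proposition}\label{prop.attained}
Every $s>s_p$ is attained.
\end{proposition}

\begin{proof}
Choose $\gamma>0$ with $s_p+5\gamma<s$. For all small $r$ we have $a_p(r)\ge r^{s_p+\gamma}$. Since $b_1$ is positive and bounded on $(0,1]$, there are arbitrarily small $r$ with $b_1(r/L_2)\le2b_1(r)$. For these, \eqref{eq.b2} and~\eqref{eq.ab} give
\[
b_2(r)\le Cb_1(r),\qquad b_1(r)\ge c\,r^{s_p+2\gamma}.
\]
Take $L\in[r^{-2\gamma},2r^{-2\gamma}]$ such that $M:=L/r$ is dyadic. Given $\phi$, let $\psi:=G_L*\phi$ and write
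\[
\psi(x+y)=\psi(x)+\nabla\psi(x)\cdot y+f_x(y).
\]
By rotation invariance, the value of $n_{1,r}$ on the affine part is $b_1(r)|\nabla\psi(x)|$. By Taylor's formula and~\eqref{eq.E2}, $\|\nabla^mf_x(y)\|_{L^p_x}\le C\jp y^2L^{-2}\omega_\phi(L)$ for $m\le2d+2$. Thus~\eqref{eq.Nprops} and~\eqref{eq.local} give
\begin{align*}
N_{1,r}(\phi)\ge N_{1,r}(\psi)&\ge b_1(r)\|\nabla\psi\|_p-Cr^{-\gamma}b_1(r)L^{-2}\omega_\phi(L)\\
&\ge\frac{b_1(r)}L\big(g_\phi(L)-Cr^\gamma\omega_\phi(L)\big).
\end{align*}
For $r$ small, $Cr^\gamma\le c_s$ and $b_1(r)/L\ge c\,r^{s_p+4\gamma}\ge4M^{-s}$. Rescaling by $L$ gives~\eqref{eq.attained} with $t=L^{-\mu}$, since~\eqref{eq.attained} is trivial when its right side is negative.
\end{proof}

\section{Universality of the exponents}\label{s.universality}

In this section $u$ is one of the flows of Theorem~\ref{thm.main}, and $C$ may also depend on $s,T_1,T_2$. Given $\nu>0$, there are a dyadic $R_0\le1$ independent of $\kappa,\eta,\epsilon$ and a dyadic $\ell_*\in[\kappa^{1/\xi},C_\nu\kappa^{1/\xi}]$ such that
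\[
\text{every }R\in[\ell_*,R_0]\text{ is $\nu$-inertial.}
\]
In case (iii) this requires $\epsilon\le\nu$, which is the only place where $\epsilon_0$ enters. The values of $\nu$ below depend only on $p$, $s$ and the data.

Applying~\eqref{eq.prop} with $R=\max(1,T_2^{1/\mu})$ and using~\eqref{eq.E1}, we have
\begin{equation}\label{eq.large}
\E[\theta_{t'}]_p^p\le C\,\E[\theta_t]_p^p\qquad(0\le t\le t'\le T_2).
\end{equation}
By~\eqref{eq.E1}, changing $r$ by a bounded factor changes $S_p(r)$ by a bounded factor. With~\eqref{eq.large}, this proves both of the bounds below when $r$ is bounded away from zero. So it suffices to treat small $\kappa$ and dyadic $r\in[\ell_*,R_0]$.

\begin{proposition}[Upper bound]\label{prop.upper}
If $s<s_p$, then $S_p(r)\le Cr^{ps}[\theta_0]_p^p$ for $r\in[\kappa^{1/\xi},1]$.
\end{proposition}

\begin{proof}
We may assume $s>s_*/2$ and $[\theta_0]_p=1$. Let $\omega(\ell)$ and $g(\ell)$ be the norms of $t^{1/\mu}\omega_{\theta_t}(\ell)$ and $t^{1/\mu}g_{\theta_t}(\ell)$ in $L^p(dt\otimes\P)$ on $[0,T_2]$. By~\eqref{eq.large}, both are at most $C$ for $\ell\le1$. The times $t\le2R^\mu$ contribute at most $CR$ to either norm. For $t\geq 2R^\mu$, a backward shift by at most $R^\mu$ changes the weight $t^{1/\mu}$ by a factor of at most $L_2$.

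Let $M$ be a large dyadic number, and take $\nu$ from Proposition~\ref{prop.comparison} with $t=1$, $r=1/M$ and error $a_p(1/M)$. For dyadic $\ell\in[\ell_*,R_0/M]$, apply~\eqref{eq.comparison} with $R=M\ell$ to $\phi=\theta_{t-R^\mu}$. This gives
\begin{equation}\label{eq.inertial-step}
g(\ell)\le2L_2\,a_p(1/M)\,\omega(M\ell)+CM\ell.
\end{equation}
For $R_0/M<\ell\le1$ we simply have $g(\ell)\le C_M\ell$.

Let $K$ be another large dyadic number. Apply~\eqref{eq.diss} with $\ell=\ell_*$, $R=K\ell_*$ and $\phi=\theta_{t_0}$, and integrate in $t_0$. Since $\ell_*^2/(\kappa R^\mu)\le C_\nu K^{-\mu}$, we get
\begin{equation}\label{eq.diss-step}
\omega(\ell_*)\le C_\nu K^{-s_*}\omega(K\ell_*)+CK\ell_*.
\end{equation}
The exponent $s_*$ may be smaller than $s$, so we use a weight that flattens near $\ell_*$:
\[
w(\ell):=\ell^s+(K\ell_*)^{s-s_*/2}\ell^{s_*/2},\qquad B:=\max_{\ell_*\le\ell\le1,\ \ell\text{ dyadic}}\frac{\omega(\ell)}{w(\ell)}<\infty.
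\]
We have $w(M\ell)\le M^sw(\ell)$ and $w(K\ell_*)\le2K^{s_*/2}w(\ell_*)$, and $\ell\le w(\ell)$ for $\ell\le1$. Dyadic sums of $w$ are at most $(1-2^{-s_*/2})^{-1}$ times their largest term. Inserting \eqref{eq.inertial-step} and~\eqref{eq.diss-step} in~\eqref{eq.E4}, we obtain, for $\kappa$ so small that $K\ell_*\le1$,
\[
B\le\big(C_1a_p(1/M)M^s+C_\nu K^{-s_*/2}\big)B+C_{M,K},
\]
where $C_1$ depends only on $d,\xi,p$. Since $s<s_p$, we have $\liminf_{M\to\infty}a_p(1/M)M^s=0$, and by~\eqref{eq.Nprops} this remains true along dyadic $M$. Choose first $M$ and then $K$ so that the bracket is at most $1/2$. Then $B\le C$. Since $w(r)\le C_Kr^s$ for $r\ge\ell_*$, and the time weight is bounded below on $[T_1,T_2]$, the claim follows.
\end{proof}

\begin{proposition}[Lower bound]\label{prop.lower}
If $s$ is attained, then $S_p(r)\ge C^{-1}r^{ps}\,\E[\theta_{T_2}]_p^p$ for $r\in[\kappa^{1/\xi},1]$.
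\end{proposition}

\begin{proof}
Let $t$ and $M$ be as in~\eqref{eq.attained}. Take $\nu$ from Proposition~\ref{prop.comparison} with this $t$, with $r=1/M$ and with error $4M^{-s}c_s$. Define
\[
J(\ell):=\big[T_1,\ T_2-t(1-M^{-\mu})^{-1}\ell^\mu\big].
\]
These intervals grow as $\ell$ decreases, and $J(R)+tR^\mu\subset J(R/M)$. Decrease $R_0$ so that $J(R_0)$ has length at least $(T_2-T_1)/2$. Now let $\omega(\ell)$ and $g(\ell)$ denote the norms of $\omega_{\theta_{t'}}(\ell)$ and $g_{\theta_{t'}}(\ell)$ in $L^p(dt'\otimes\P)$ on $J(\ell)$. Because the intervals are nested, these satisfy~\eqref{eq.E4}. By~\eqref{eq.attained} and~\eqref{eq.comparison},
\begin{equation}\label{eq.lower-step}
g(R/M)\ge4M^{-s}\big(g(R)-2c_s\omega(R)\big)\qquad\text{for }R\in[\ell_*,R_0].
\end{equation}
Fix a dyadic $r\in[\ell_*,R_0]$. Let $B$ be the maximum of $\ell^{-s}g(\ell)$ over dyadic $\ell\in[r,R_0]$, and let $R$ be a maximizer. We claim that $g(R)\le C\omega(r)$.

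If $R<Mr$, this follows from~\eqref{eq.E1} and~\eqref{eq.E2}. Otherwise $g(R/M)\le M^{-s}g(R)$ by maximality. Then~\eqref{eq.lower-step}, \eqref{eq.E4} and maximality give
\[
\tfrac34g(R)\le2c_s\omega(R)\le2c_sC_0\Big(\omega(r)+\frac{g(R)}{1-2^{-s}}\Big)\le\tfrac14\omega(r)+\tfrac14g(R),
\]
which proves the claim.

It follows that $B\le Cr^{-s}\omega(r)$. Using~\eqref{eq.E4} once more, $\omega(R_0)\le C_0\omega(r)+CB\le Cr^{-s}\omega(r)$. Finally, $\omega(r)^p\le CS_p(r)$, while $\E[\theta_{T_2}]_p^p\le C\omega(R_0)^p$ by~\eqref{eq.E1} and~\eqref{eq.large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Proposition~\ref{prop.two} gives $\zeta_p>0$. Apply Proposition~\ref{prop.upper} with $s=s_p-\gamma/p$, and Propositions~\ref{prop.attained} and~\ref{prop.lower} with $s=s_p+\gamma/p$.
\end{proof}

\section{Anomalous scaling}\label{s.anomalous}

A brief, strong strain compresses the scalar into a front without reducing its amplitude. Such an event is unlikely, but in an $L^p$ norm only the $p$th root of its probability is paid. This is the mechanism proposed in the physics literature for the slow growth of $\zeta_p$~\cite{BL,CLMV}. Criterion~\eqref{eq.attained} lets us use it on a single range of scales.

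\begin{proposition}\label{prop.strain}
Every $s>0$ is attained for all sufficiently large $p$.
\end{proposition}

\begin{proof}
Fix a dyadic $M$ with $M^s\ge8d$, and let $r:=1/M$ and $\Phi:=\operatorname{diag}(r,1/r,1,\dots,1)$. Then $G_*(h):=G_r(\Phi h)$ is the Gaussian density with standard deviations $1,r^2,r,\dots,r$, and $\partial_1G_*(h)=r(\partial_1G_r)(\Phi h)$. Let $\gamma:=c_s/(2dC_0)$. All choices in Steps 1 and 2 are independent of $p$.

\emph{Step 1: a localized strain.} Let $\varphi$ be real and even with $\hat\varphi\in C_c^\infty$ and $\varphi(0)=\log M$. For $\lambda\ge1$ set
\[
v:=(-\partial_2,\partial_1,0,\dots,0)\big(x_1x_2\,\varphi(x/\lambda)\big).
\]
This field is odd and divergence-free, and is Lipschitz uniformly in $\lambda$. Its time-one map $\Phi_v$ satisfies $|\Phi_v(h)|\ge c|h|$ and tends to $\Phi$ as $\lambda\to\infty$. By dominated convergence we can fix $\lambda$ so that
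\[
\int\big|r(\partial_1G_r)(\Phi_v(h))-\partial_1G_*(h)\big|\jp h\,dh\le\gamma.
\]

\emph{Step 2: a change of measure.} Consider the flow defining $P^L$ on a time interval $[0,t]$, $t\le1$, and a particle $X^0$ started at $x$. Let $v^L$ be the $2\pi L$-periodization of $v$, a trigonometric polynomial with $v^L(0)=0$ and mean zero. For large $L$, the squared Cameron--Martin norm of $v^L$, or of any translate, is at most
\[
CL^{-d}\sum_k|\hat v(k)|^2|k|^{d+\xi}\le C_v.
\]
By Girsanov's theorem there is a measure $\mathbb Q=\mathcal Z\,\P$ under which the velocity acquires the additional drift $t^{-1}v^L(\cdot-X^0)$. The density is the exponential of a martingale with quadratic variation at most $C_v/t$, so
\begin{equation}\label{eq.density}
\|\mathcal Z\|_{L^{p/(p-1)}(\P)}\le\exp\Big(\frac{C_v}{2t(p-1)}\Big).
\end{equation}
Let $Z$ be the position, relative to $X^0$, of a particle started at $x+h$. Under $\mathbb Q$ it has drift $t^{-1}v^L(Z)$, and its martingale part $\mathcal M$ has quadratic variation growing at rate at most $C|Z|^\xi$. The Gr\"onwall and Burkholder--Davis--Gundy inequalities give, uniformly in large $L$,
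\[
\|Z_t-\Phi_{v^L}(h)\|_{L^q(\mathbb Q)}\le C_v\big\|\sup\nolimits_{[0,t]}|\mathcal M|\big\|_{L^q(\mathbb Q)}\le C_{q,v}\,t^{1/2}\jp h^{\xi/2}.
\]
Let $Q^{L,t}(h):=\E_{\mathbb Q}\,r(\partial_1G_r)(Z_t)$, which does not depend on $x$. Since $\xi<2$, it decays faster than any power of $h$, uniformly in $t$ and large $L$. By dominated convergence we can fix $t$ so small that
\begin{equation}\label{eq.Q}
\limsup_{L\to\infty}\int|Q^{L,t}-\partial_1G_*|(h)\,\jp h\,dh\le2\gamma.
\end{equation}

\emph{Step 3: conclusion.} Take $p$ so large that the right side of~\eqref{eq.density} is at most $2$. By~\eqref{eq.duality} and H\"older's inequality,
\[
\Big|\int\delta_h\phi(x)\,Q^{L,t}(h)\,dh\Big|=\big|\E\,\mathcal Z\,r\partial_1G_r*P^L_t\phi(X^0_t)\big|\le2\big\|r\nabla G_r*P^L_t\phi(X^0_t)\big\|_{L^p(\P)}.
\]
Take the $L^p$ norm in $x$ and let $L\to\infty$. By~\eqref{eq.reference}, \eqref{eq.Q} and~\eqref{eq.E1},
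\[
2N_{t,r}(\phi)\ge\|\partial_1G_**\phi\|_p-2C_0\gamma\,\omega_\phi(1).
\]
There is a degenerate Gaussian measure $G$ with $G_**G=G_1$. Applying the last inequality to $G*\phi$ and using~\eqref{eq.Nprops}, we may replace $G_*$ by $G_1$. The same bound holds for each $\partial_i$. Averaging over $i$ gives
\[
N_{t,1/M}(\phi)\ge\frac1{2d}\big(g_\phi(1)-c_s\omega_\phi(1)\big).
\]
Since $1/(2d)\ge4M^{-s}$, this implies~\eqref{eq.attained}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.exponents}]
The value of $\zeta_2$ is in Proposition~\ref{prop.two}. Suppose that $s$ is attained. Apply Propositions~\ref{prop.upper} and~\ref{prop.lower} to the Kraichnan flow with $\theta_0=x_1$ and $r=\eta=\kappa^{1/\xi}\to0$. We get $r^{s}\le Cr^{s'}$ for every $s'<s_p$, and so $s_p\le s$. Proposition~\ref{prop.strain} now gives $s_p\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.main}]
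Choose an even $p_0$ with $\zeta_{p_0}/p_0\le\gamma/2$. Apply Theorem~\ref{thm.main} with $p=2$ and with $p=p_0$, recalling that $[\theta_{T_2}]_p\ge c$ when $\theta_0=x_1$. The case $p>p_0$ follows because $S_p^{1/p}$ is nondecreasing in $p$.
\end{proof}

\appendix

\section{Control on the particle motion}\label{a.particles}

For the Kraichnan flow the particles are martingales with $d\langle X^a,X^b\rangle=(D(X^a-X^b)+2\kappa\delta_{ab}I)\,dt$. Both propositions then follow from~\eqref{eq.D}, the Burkholder--Davis--Gundy inequality and uniqueness for~\eqref{eq.H}. So let $u$ be a cascade. We work under $\P_{t_0}$, and let $\G_t$ be generated by $\F_t$ and the Brownian motions up to time $t$.

Fix a layer $j$ and write $t_n:=n\tau_j$. For a particle $X$ and $t_n\ge t_0$, let $Y$ solve
\[
dY=u_{<j}(t,Y)\,dt+\sqrt{2\kappa}\,dB\quad\text{on }I_{j,n},\qquad Y_{t_n}=X_{t_n},
\]
with the same Brownian motion as $X$. By Gr\"onwall's inequality and~\eqref{eq.sizes},
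\begin{equation}\label{eq.XY}
|X_t-Y_t|\le Ck_j\ell_j,\qquad|u_j(t,X_t)-u_j(t,Y_t)|\le C\ell_j^{\xi-1}.
\end{equation}
The path $Y$ does not depend on $\varsigma_{j,n}$. So by (A1) the average of $u_j(t,Y_t)$ over $\varsigma_{j,n}$ vanishes.

\begin{proof}[Proof of Proposition~\ref{prop.increments}]
Let $c_1\in(0,1]$ be small. Let $\mathsf m$ be the supremum of $\|Z_{t'\wedge T}-Z_{t\wedge T}\|_{L^q}/(t'-t)^{1/2}$ over $0<t'-t\le c_1R^\mu$. It is finite because $u$ is bounded. Fix such $t,t'$, let $\Delta:=t'-t$, and consider the contribution of layer $j$,
\[
J_j:=\int_{t\wedge T}^{t'\wedge T}\big(u_j(s,X^1_s)-u_j(s,X^0_s)\big)\,ds.
\]
The integrand is at most $CU_j\min(1,R/\ell_j)$. Its integral over a set of length at most $\min(\tau_j,\Delta)$ is thus bounded by a constant times
\[
\mathsf b_j:=\Delta^{1/2}\ell_j^{\xi/2}\min(1,R/\ell_j).
\]
This handles the layers with $\tau_j>\Delta$.

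For the other layers, discard the times before the first $t_n\ge t$, at cost $C\mathsf b_j$. On each later interval $I_{j,n}$ with $t_n<t'\wedge T$, replace the integrand by
\[
\begin{cases}
u_j(s,Y^1_s)-u_j(s,Y^0_s)&\text{if }\ell_j\le R,\\
u_j(s,Y^0_s+Z_{t_n})-u_j(s,Y^0_s)&\text{if }\ell_j>R.
\end{cases}
\]
The new integrand obeys the same bound on all of $I_{j,n}$, so completing the last interval costs $C\mathsf b_j$. We are left with at most $2\Delta/\tau_j$ martingale differences for $(\G_{t_n})$, each bounded by $C\tau_jU_j\min(1,R/\ell_j)$. By Burkholder's inequality their sum has $L^q$ norm at most $C_q\mathsf b_j$.

It remains to bound the replacement error. If $\ell_j\le R$, it is at most $C\Delta\ell_j^{\xi-1}$ by~\eqref{eq.XY}. If $\ell_j>R$, then for $s\le T$ the two integrands differ by at most
\[
CU_j\ell_j^{-2}R\,|X^0_s-Y^0_s|+CU_j\ell_j^{-1}|Z_{s\wedge T}-Z_{t_n\wedge T}|.
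\]
Since $s-t_n\le\tau_j\le\Delta$, the error has $L^q$ norm at most $C\Delta(R\ell_j^{\xi-2}+\mathsf m\,\ell_j^{\xi/2-1})$. Using $1<\xi<2$, we obtain in all cases, for some $c>0$,
\begin{equation}\label{eq.layer}
\|J_j\|_{L^q}\le C_q\Delta^{1/2}\min(\ell_j/R,R/\ell_j)^c\big(R^{\xi/2}+c_1^{1/2}\mathsf m\big).
\end{equation}
Sum over $j$ and add the Brownian increment. This gives $\mathsf m\le C_q(R^{\xi/2}+c_1^{1/2}\mathsf m)$, so $\mathsf m\le C_qR^{\xi/2}$ for $c_1$ small. Subdividing the time interval gives~\eqref{eq.increments}.

On the event in~\eqref{eq.tail} we have $|Z_{(t_0+t)\wedge T}-Z_{t_0}|\ge R/2$. So~\eqref{eq.tail} follows from Chebyshev's inequality when $t\le R^\mu$, and it is trivial otherwise.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.limit}]
\emph{Step 1: tightness and the remote layers.} Fix a bounded interval of rescaled time. Apply~\eqref{eq.increments} to $X^a-X^0$ with $KR$ in place of $R$, for $K$ large. The process is stopped within our time interval with probability $O(K^{-\mu})$, and Kolmogorov's criterion applies to the stopped process. So the rescaled processes are tight.

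For $L\gg K$, let $\mathcal J$ be the set of $j$ with $R/L\le\ell_j\le LR$. By~\eqref{eq.layer} and Kolmogorov's criterion, the layers outside $\mathcal J$ contribute $O_K(L^{-c})$ to the rescaled stopped process, uniformly in time and in $L^q$. The Brownian motions contribute $O(\nu^{1/2})$.

\emph{Step 2: the layers near $R$ have no drift.} Fix $L$ and $j\in\mathcal J$, and drop the index $j$. Let $e:=\epsilon\ell^\sigma$. Then $k\le e\to0$ along the sequence, and eventually $\kappa\le\ell^\xi$, so that $\kappa\tau\le k^2\ell^2$. Fix a particle $X$ and an interval $I=I_{j,n}$ with $t_n\ge t_0$. Write $w=w_{j,n}$ and $x_n=X_{t_n}$, and let $y$ be the trajectory of $u_{<j}$ from $x_n$. In this step, $O(\cdot)$ refers to all moments conditional on $\G_{t_n}$.

For $t\in I$, Gr\"onwall's inequality gives $X_t-y_t=O(k\ell)$. By (A2), (A4) and Taylor's formula,
\begin{align}
w(t,X_t)&=\bar w(x_n)+O(e),\label{eq.first}\\
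w(t,X_t)&=w(t,y_t)+(X_t-y_t)\cdot\nabla\bar w(x_n)+O(ke).\label{eq.second}
\end{align}
Subtracting the equations for $X$ and $y$, and using~\eqref{eq.sizes} and~\eqref{eq.first}, we get
\[
X_t-y_t=U\bar w(x_n)\int_{t_n}^t\chi(s/\tau-n)\,ds+\Xi_t+O(ke\ell),\qquad\Xi_t:=\int_{t_n}^tu_{>j}(s,X_s)\,ds+\sqrt{2\kappa}(B_t-B_{t_n}).
\]
Insert this in~\eqref{eq.second} and condition on $\G_{t_n}$. There are three terms to consider. The term $w(t,y_t)$ has mean zero by (A1). Next, $\E\,\bar w\cdot\nabla\bar w=\nabla\cdot\E\,\bar w\otimes\bar w=0$ by (A2) and (A3). Finally, \eqref{eq.XY} applied to the finer layers gives
\[
\big|\E[\Xi_t\mid\G_{t_n},\varsigma_{j,n}]\big|\le C\tau\sum_{i>j}\ell_i^{\xi-1}\le Ck^2\ell,
\]
while $\nabla\bar w(x_n)$ is measurable with respect to the conditioning. Hence $|\E[w(t,X_t)\mid\G_{t_n}]|\le Cke$.

Together with~\eqref{eq.first}, this shows that
\[
\int_Iu_j(t,X_t)\,dt-U\tau\,\bar w(x_n)
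\]
has conditional mean $O(k^2e\ell)$ and conditional variance $O(k^2e^2\ell^2)$. Our time interval contains at most $C_Lk^{-2}$ intervals $I$. By Doob's inequality, the maximum of the partial sums of these errors has $L^2$ norm at most $C_Le\ell=o(R)$. Incomplete intervals contribute at most $Ck\ell=o(R)$.

\emph{Step 3: the limit.} By Step 2, the displacement of $X^a$ due to the layers in $\mathcal J$ is, up to $o(R)$, the martingale
\[
\mathcal M^a_t:=\sum_{j\in\mathcal J}\ \sum_{t_0\le n\tau_j\le t}U_j\tau_j\,\bar w_{j,n}(X^a_{n\tau_j}),
\]
whose jumps are uniformly $o(R)$. Terms of different layers born at the same time are conditionally independent and centered. So by (A3), as long as the particles are within distance $1$, the predictable covariation is
\[
\langle\mathcal M^a,\mathcal M^b\rangle_t=\sum_{j\in\mathcal J}\ \sum_{t_0\le n\tau_j\le t}\tau_j\,\ell_j^\xi\,\Gamma\big((X^a_{n\tau_j}-X^b_{n\tau_j})/\ell_j\big).
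\]
In rescaled time this is a Riemann sum whose mesh tends to zero. By tightness, the rescaled martingales $R^{-1}(\mathcal M^a-\mathcal M^0)$ therefore have the covariation~\eqref{eq.H}, up to $o(1)$ in probability, with $A(y)$ replaced by
\[
R^{-\xi}\sum_{j\in\mathcal J}\ell_j^\xi\big(\Gamma(0)-\Gamma(Ry/\ell_j)\big)=A(y)+O\big(L^{-\xi}+L^{-\mu}|y|^2\big).
\]
Now let $L\to\infty$ sufficiently slowly along the sequence. Then the rescaled process differs, by an error tending to zero uniformly in probability, from $h$ plus a martingale with vanishing jumps and asymptotic covariation~\eqref{eq.H}. By the standard martingale problem argument~\cite[proof of Theorem~7.4.1]{EK}, every limit point is a continuous local martingale satisfying~\eqref{eq.H}. Its law is unique, which completes the proof.
\end{proof}

\end{document}
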